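\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[breaklinks]{hyperref}

\newcommand{\cX}{\mathscr X}\newcommand{\cY}{\mathscr Y}
\newcommand{\cH}{\mathscr H}\newcommand{\cU}{\mathscr U}
\newcommand{\cE}{\mathscr E}\newcommand{\cG}{\mathscr G}
\newcommand{\cJ}{\mathscr J}\newcommand{\cO}{\mathscr O}
\newcommand{\cW}{\mathscr W}
\newcommand{\fE}{\mathfrak E}\newcommand{\fm}{\mathfrak m}
\newcommand{\bF}{\mathbb F}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\et}{\acute{\mathrm E}\mathrm t}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
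\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set Up}
\newtheorem{revision}[thm]{Revision}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{scholion}[thm]{Scholion}
\numberwithin{equation}{section}

\title{Lefschetz theorems for champs in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the global and the local Lefschetz theorem for pro-finite \'etale
homotopy in every degree. The global theorem holds for proper
Deligne--Mumford champs over an arbitrary base, and extends McQuillan's theorem
for $\Pi_2$. The local theorem holds for every excellent Henselian local ring
and at every prime, including the residue characteristic of a ring of mixed
characteristic. It implies that homotopy depth falls by at most one on a
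hypersurface. Both are cases of one theorem for sheaves of spaces, which is
proved by reduction to absolute integral closures. Examples show that neither
excellence nor pro-finite completion can be dropped.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{F.A.Q.}

\subsection{The theorem}

\subsubsection{What is proved?}
A champ is a Deligne--Mumford stack with quasi-compact separated diagonal, and
$\pi_q$ denotes the homotopy groups of its \'etale homotopy type, pro-finitely
completed at all primes. The \emph{link} $L_x$ of a geometric point $x$ is the
strict localisation at $x$ minus its closed point. On a champ proper over a
field, or on the punctured spectrum of a local ring, let $\delta(x)$ be the
dimension of the closure of $x$. An open part $\cU$ has \emph{homotopy depth
at least $n$} if
\begin{equation}\label{depth}
L_x \text{ is $(n-\delta(x)-2)$-connected for every geometric point $x$ of }\cU .
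\end{equation}
Here $(-1)$-connected means non-empty, and lower connectivity is no condition.
This is the \'etale form of Grothendieck's rectified homotopical depth.

\begin{main}
Let $n$ and $c\ge1$ be integers, and let $\cH\subset\cX$ be closed with
complement $\cU$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\cX$ is a champ proper over an algebraic space $S$. Over each point
of $S$ there is a geometric fibre $\cU_s$ which has homotopy depth at least $n$
and is a union of $c$ open sub-champs with affine moduli spaces.
\item[(b)] $\cX$ is the punctured spectrum of an excellent Henselian local
ring, and $\cU$ has homotopy depth at least $n$ and is a union of $c$ affine
opens.
\end{enumerate}
Then $\pi_q(\cH)\to\pi_q(\cX)$ is bijective for $q<n-c$ and surjective for
$q=n-c$, at every base point.
\end{main}

The covering condition holds if $\cH$ is the common zero locus of $c$ sections
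of ample bundles in (a), or of $c$ elements of the maximal ideal in (b).
There is no hypothesis of flatness or tameness, and the equations may be zero
divisors.

\subsubsection{How does this compare with the theorem for
\texorpdfstring{$\Pi_2$}{Pi2}?}
McQuillan \cite{McQ} proves that a hyperplane section induces isomorphisms on
$\pi_q$, $q\le n-2$, for $n=2,3,4$. His base is locally Noetherian, and his
depth hypotheses bear on all of $\cX$. Part (a) allows every $n$ and every
base, and assumes nothing along $\cH$. At closed points \cite{McQ} permits a
Zariski local form of the hypothesis, and \ref{zar} extends that variant to
all degrees as well.

The introduction of \cite{McQ} proposes an induction for the higher degrees
without carrying it out. It also leaves open whether cutting by a hyperplane
lowers homotopy depth by at most one. Part (b) shows that it does, \ref{cut}.

\subsubsection{Can the remaining hypotheses be removed?}
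The range is sharp for a smooth complete intersection of $c$ hypersurfaces of
large degree in $\bP^n$. Without excellence, (b) fails for $\pi_0$,
\ref{nonexc}. Without pro-finite completion, (a) fails even for an ample
divisor in $\bP^3\times\bP^2$, \ref{noncomplete}.

\subsection{Earlier work and the method}

\subsubsection{What was known?}
Grothendieck conjectured the local and global theorems for complex analytic
spaces in \cite[XIII]{SGA2}, and Hamm and L\^e \cite{HL} proved them.
Halpern-Leistner \cite{HaL} treats smooth complex champs. For schemes, the
fundamental group is the subject of Mich\`ele Raynaud's work \cite{Ray}, and
we claim nothing new in that degree. Cohomology prime to the residue
characteristics is treated in her expos\'e \cite[XIV]{SGA2}, under
hypotheses for which Gabber's theorems \cite{ILO} now substitute. See
\cite{AB} for recent global results with such coefficients.

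At the residue characteristic $p$, Artin vanishing for $\bF_p$-sheaves on
varieties of characteristic $p$ is in \cite{BBLSZ}. \v Cesnavi\v cius and
Scholze \cite{CS} bound \'etale depth, at all primes, by the number of
equations needed in a \emph{regular} ring.

\subsubsection{What, then, is new?}
For projective schemes over a field, one could presumably assemble (a) from
these sources and the Hurewicz theorem, although we know of no reference. They
do not give (b). In mixed characteristic its $p$-part appears to be new even
for cohomology. So does the theorem for sheaves of spaces of arbitrary
truncation level, \ref{sheaves}, from which both parts follow.

\subsubsection{How does the proof go, and what does it borrow?}
A non-abelian form of the Cousin resolution builds a sheaf out of direct
images from geometric points, \ref{dev}. This reduces everything to the
absolute integral closure $Y^+$ of an integral scheme, where no depth
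hypothesis remains, \ref{key}. Since $Y^+$ is contractible, it is enough to
treat cohomology and $\pi_1$ separately.

Away from $p$ the cohomology is controlled by Gabber's theorems. At $p$ we use
Bhatt's vanishing theorem \cite{Bh,BMP}, and pass from coherent to \'etale
cohomology by tilting, as in \cite{CS}. The description of the constant sheaf
on $Y^+$ as a direct image from the generic point is also used in \cite{Bh}.
For $\pi_1$ we need an algebraisation statement of the kind found in
\cite{Ray,Fa} and in the chapter ``Algebraic and Formal Geometry'' of
\cite{St}. A direct proof is given in \ref{alg}.

\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Roman{section}.\alph{subsection}}

\section{Sheaves of spaces}

\subsection{Torsion sheaves}

\begin{setup}
The unqualified word \emph{space} means homotopy type. A map of spaces is
\emph{$r$-truncated} if its fibres have no homotopy above degree $r$. For
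$r=-1$ this means that they are empty or contractible, and for $r\le-2$ that
the map is an equivalence. Such maps are stable under composition, base change,
limits and filtered colimits.

A space is \emph{$\pi$-finite} if it is truncated and all its homotopy sets are
finite. It is \emph{torsion} if it is truncated and its groups $\pi_q$,
$q\ge1$, are locally finite. A \emph{sheaf} is a sheaf of spaces on the small
\'etale site which is $m$-truncated for some $m$. It is torsion if its stalks
are. Filtered colimits and totalisations of sheaves are only taken with $m$
fixed. For $T\to\cX$ we write $F(T)$ for the sections of the pull-back of $F$,
and we identify a space with the constant sheaf that it defines.
\end{setup}

\begin{revision}\label{rev}
We use the following standard facts, for which see \cite{HHW} and
\cite[Appendix A]{SAG}.

(a) Equivalences are detected on stalks. On quasi-compact quasi-separated
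(qcqs) champs, sections commute with filtered colimits of sheaves, and turn
limits of champs along affine transition maps into colimits. So the stalk at
$y$ of a qcqs direct image is the space of sections over the pre-image of the
strict localisation at $y$. Direct image along an integral map commutes with
base change.

(b) The totalisation of a cosimplicial $m$-truncated object equals a partial
totalisation, so it is a finite limit.

(c) Torsion sheaves are stable under pull-back, finite limits, filtered
colimits and qcqs direct image. Indeed, locally finite groups are stable under
subquotients and extensions. For $T$ qcqs and $i\ge1$, the group
$\pi_i(F(T),s)$ has a finite filtration by subquotients of the locally finite
groups $H^{q-i}(T,\pi_q(F,s))$.

(d) Proper base change holds for locally constant sheaves with $\pi$-finite
stalks. For schemes this is \cite{Ch}; see also \cite{HHW}. A champ proper over
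an affine scheme has a finite surjective cover by a scheme
\cite[Theorem B]{Ry}. A sheaf is the totalisation of its direct images from
the \v Cech nerve of this cover, as one checks on stalks. By (b), the case of
champs follows.
\end{revision}

\subsection{Connectivity}

By the pro-finite Hurewicz theorem, a qcqs scheme $T$ is $k$-connected if and
only if it is non-empty (if $k\ge-1$), it is connected (if $k\ge0$), its finite
\'etale covers split (if $k\ge1$), and $H^q(T,\bF_\ell)=0$ for $1\le q\le k$
and all primes $\ell$.

\begin{lem}\label{obs}
If $T$ is $k$-connected and $K$ is an $m$-truncated torsion space, then
$K\to K(T)$ is $(m-k-2)$-truncated.
\end{lem}

\begin{proof}
Any map of $m$-truncated spaces is $m$-truncated, which settles $k\le-2$.
Otherwise choose a geometric point $t$. Our map is a section of the evaluation
$K(T)\to K$ at $t$, so it suffices to show that evaluation is
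$(m-k-1)$-truncated.

By obstruction theory on the Postnikov tower of $K$, the homotopy in degree $i$
of the fibre through a section $s$ is trivial as soon as the relative groups
$H^{q-i}(T,t;\pi_q(K,s))$ are, for $i\le q\le m$. The coefficients are locally
constant, so relative $H^0$ is trivial if $k\ge0$. If $k\ge1$, every torsor
under a locally finite group is trivial, since it is induced from a finite
subgroup. The coefficients are then constant, and relative $H^j$ is trivial for
$j\le k$. Hence the fibres have no homotopy in degrees $i\ge m-k$.
\end{proof}

\begin{defn}
Let $\et_n(\cX)$ be the category of locally constant sheaves with $\pi$-finite
$(n-1)$-truncated stalks. For $n=1,2$ these are the categories of finite
coverings in \cite{McQ}. A map $\cH\to\cX$ is \emph{$n$-connected} if
$F(\cX)\to F(\cH)$ is an equivalence for all $F\in\et_n(\cX)$.
\end{defn}

\begin{fact}\label{groups}
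An $n$-connected map is bijective on $\pi_q$ for $q<n$, and surjective on
$\pi_n$. Restriction along it is fully faithful on $\et_n$ and an equivalence
on $\et_{n-1}$.
\end{fact}

\begin{proof}
Write the map $H\to X$ of pro-finite homotopy types as a cofiltered limit of
maps $H_\alpha\to X_\alpha$ of $\pi$-finite spaces. Factor these functorially
as $H_\alpha\to W_\alpha\to X_\alpha$, where the second map is
$(n-1)$-truncated, and the first is bijective on $\pi_q$ for $q<n$ and
surjective on $\pi_n$. The limit $H\to W$ has the same effect on homotopy
groups.

The pull-back of $W_\alpha$ to $\cX$ lies in $\et_n(\cX)$, so its given section
over $\cH$ extends uniquely. Thus $W\to X$ has a section $\sigma$ under $H$.
For $q\le n$ the map $\pi_q(\sigma)$ is injective, and it is surjective because
$\pi_q(H)\to\pi_q(W)$ is. This proves the first assertion.

For the second, the sheaf of maps between two objects of $\et_n$ lies in
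$\et_n$. Objects of $\et_{n-1}$ with stalk $K$ are the sections of
$B\mathrm{Aut}(K)$, which also lies in $\et_n$.
\end{proof}

\subsection{Reduction to geometric points}

\begin{defn}
Let $m:|\cX|\to\bZ\cup\{\infty\}$ be a function. A sheaf $F$ is
\emph{$m$-bounded} if $F_x\to F(L_x)$ is $m(x)$-truncated for every geometric
point $x$. There is no condition where $m(x)=\infty$.
\end{defn}

\begin{prop}\label{dev}
Let $g:\cX\to\cY$ be a map of Noetherian champs, $\cH\subset\cY$ closed, and
$r\in\bZ$. Call a sheaf $F$ on $\cX$ \emph{good} if
\[
F(\cX)\longrightarrow\Psi(F):=(g_*F)(\cH)
\]
is $r$-truncated. Suppose that $x_*K$ is good for every geometric point $x$ and
every $m(x)$-truncated torsion space $K$. Then every $m$-bounded torsion sheaf
is good.
\end{prop}

\begin{proof}
By \ref{rev}, good sheaves are stable under filtered colimits and
totalisations. They are also stable under extension, in the following sense.
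Let $F\to F'$ be a map such that $F'$ is good and the fibre $F_s$ over every
$s\in F'(\cX)$ is good. Then $F$ is good, because both maps in
\[
F(\cX)\longrightarrow F'(\cX)\times_{\Psi(F')}\Psi(F)\longrightarrow\Psi(F)
\]
are $r$-truncated. The first is $F_s(\cX)\to\Psi(F_s)$ over each $s$, and the
second is a base change of $F'(\cX)\to\Psi(F')$.

Let $F$ be $m$-bounded and torsion. We use Noetherian induction on a reduced
closed $Z\subset\cX$ outside which $F$ is contractible. The case
$Z=\emptyset$ is trivial. Otherwise let $\eta$ be a generic point of $Z$. Let
$j_V:V\to\cX$ run over the opens containing $\eta$ and $\cX\setminus Z$, and
put
\[
F'=\varinjlim_V j_{V*}j_V^*F .
\]
We apply the extension property to $F\to F'$.

\emph{The sheaf $F'$ is good.} The limit of the $V\cap Z$ is the residual gerbe
$b:\cG\to\cX$ at $\eta$. Since $F$ is a direct image from $Z$, we have
$F'=b_*b^*F$. Choose an \'etale cover of $\cG$ by the spectrum of a field, and
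let $a:\bar\eta\to\cG$ be its separable closure. By descent and \ref{rev}(b),
$b^*F$ is the totalisation of the sheaves
\[
(a_*a^*)^{q+1}b^*F=a_*K^q,\qquad q\ge0,
\]
where each $K^q$ is a filtered colimit of finite powers of the stalk
$F_{\bar\eta}$. The link of $\bar\eta$ misses $Z$, so $F(L_{\bar\eta})$ is
contractible. Hence $F_{\bar\eta}$ and all the $K^q$ are $m(\eta)$-truncated
and torsion. So $F'$ is a totalisation of good sheaves $\bar\eta_*K^q$.

\emph{The fibres are good.} A section $s\in F'(\cX)$ comes from some $F(V_0)$.
Then $F_s$ is the colimit over $V\subset V_0$ of the fibres $G_V$ of
$F\to j_{V*}j_V^*F$ over $s$. Each $G_V$ is torsion and contractible on $V$,
so it satisfies the boundedness condition at the points of $V$. If
$x\notin V$, then the stalk of $j_{V*}j_V^*F$ at $x$ and its sections over $L_x$
are both $F(V\times_\cX L_x)$. Therefore $(G_V)_x\to G_V(L_x)$ is a base change
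of $F_x\to F(L_x)$. Thus $G_V$ is $m$-bounded, and it is good by induction,
since $\cX\setminus V\subsetneq Z$.
\end{proof}

\section{Absolute integral closures}

\subsection{The statement}

\begin{setup}\label{plus}
For an integral scheme $Y$, let $Y^+$ be its normalisation in an algebraic
closure $\bar\eta$ of its generic point. The local rings of $Y^+$ are strictly
Henselian. Computing stalks therefore shows that a constant sheaf $K$ on $Y^+$
is the direct image of $K$ from $\bar\eta$. In particular $K(Y^+)=K$. For
$H\subset Y$ closed we put $H^+=H\times_YY^+$.
\end{setup}

The aim of this chapter is

\begin{thm}\label{key}
Let $Y$ be an integral scheme of dimension $n$ which is either
\begin{enumerate}
\item[(G)] proper over a field, or
\item[(L)] the punctured spectrum of an excellent Henselian local domain $A$.
\end{enumerate}
If $H\subset Y$ is closed and $U=Y\setminus H$ is affine, then $H^+$ is
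$(n-2)$-connected.
\end{thm}

We may assume that $U\neq\emptyset$. Without changing $Y^+$, we may pass to a
component over the algebraic closure of the field, or to a component of the
strict Henselisation of $A$. So from now on the field is algebraically closed
and $A$ is strictly Henselian. Note that $\dim A=n+1$.

\subsection{Lefschetz for \texorpdfstring{$\pi_0$}{pi0} and cohomology}

\begin{revision}\label{inputs}
Let $S$ be the spectrum of an excellent strictly Henselian local domain, with
closed point $s$. Let $f:U\to S$ be dominant, separated and of finite type with
$U$ integral. Let $d$ be the sum of $\dim S$ and the dimension of the generic
fibre. We quote three theorems.

(a) (Gabber, \cite[XIII, XV--XVII]{ILO}.) Let $\ell$ be invertible on $S$.
Constructible $\bF_\ell$-complexes on separated $S$-schemes of finite type have
a duality $D$ which exchanges direct image and direct image with proper
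support. On $S$, the group $H^q_s(DM)$ is dual to $H^{-q}(M_s)$. If $U$ is
regular, then $D\bF_\ell=\bF_\ell(d)[2d]$. If $U$ is affine, then
$H^q(U,G)=0$ for $q>d$ and every constructible sheaf $G$.

(b) (Bhatt \cite{Bh}, in the form of \cite[\S3]{BMP}; over a field,
Hochster--Huneke \cite{HH}.) Let $s$ have characteristic $p>0$, let $X$ be
integral and projective over $S$, and let $L$ be ample. Then
$H^q_{X_s}(X^+,L^{-1})=0$ for $q<\dim X$.

(c) (\cite[2.2.7]{CS}.) Let $B$ be a ring with an element $\varpi$ such that
$\varpi^p=p$. Suppose that $B$ has bounded $p$-power torsion and that its
$p$-adic completion $\hat B$ is perfectoid, with tilt $B^\flat$. Then,
functorially in $B$,
\[
R\Gamma_{V(p)}(\Spec B,\bF_p)\simeq R\Gamma_{V(p^\flat)}(\Spec B^\flat,\bF_p).
\]
In the reference $B$ is Henselian along $p$, but Henselisation does not change
the left hand side.
\end{revision}

\begin{prop}\label{van}
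In the notation of \ref{inputs}, let $U$ be affine with geometric generic point
$\bar\eta$. Then for every prime $\ell$,
\[
H^q_s(S,Rf_!\,\bar\eta_*\bF_\ell)=0\qquad\text{for } q<d .
\]
\end{prop}

\begin{proof}
Suppose first that $\ell$ is invertible. Then $\bar\eta_*\bF_\ell$ is the
filtered colimit of the $Ra_*\bF_\ell$, where $a:V\to U$ runs over the regular
integral affine \'etale neighbourhoods of $\bar\eta$. By \ref{inputs}(a), the
group $H^q_s(Rf_!Ra_*\bF_\ell(d))$ is dual to $H^{2d-q}(U,a_!\bF_\ell)$, which
vanishes for $q<d$.

Now let $\ell=p$ be the residue characteristic. Embed $U$ as a closed subscheme
of an affine space over $S$, and let $X$ be its projective closure, so that
$\dim X=d$. Let $D=X\setminus U$ be the hyperplane section at infinity, and
$j:U^+\to X^+$ the inclusion. By \ref{plus}, we must show that
\begin{equation}\label{goal}
R\Gamma_{X_s}(X^+,j_!\bF_p)\ \text{ lies in degrees }\ge d .
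\end{equation}

Let $\cJ\subset\cO_{X^+}$ be the radical ideal of $D^+$. If $h$ is a local
equation of $D$, normality gives $\cJ=\bigcup_eh^{1/p^e}\cO_{X^+}$. Each ideal
in this union is the pull-back of the inverse of an ample bundle on a finite
cover of $X$. So by \ref{inputs}(b),
\begin{equation}\label{coh}
R\Gamma_{X_s}(X^+,\cJ)\ \text{ lies in degrees }\ge d .
\end{equation}
If $p=0$ on $S$, then \eqref{goal} follows from the Artin--Schreier sequence
$0\to j_!\bF_p\to\cJ\to\cJ\to0$.

There remains mixed characteristic. Cover $X$ by finitely many affine opens on
which $D$ is principal, in such a way that some of them cover
$X\setminus X_s$. Let $V=\Spec C$ run over the pre-images in $X^+$ of their
intersections. For a presheaf of complexes $P$ on these $V$, let $\check C(P)$
be the fibre of the map from the \v Cech complex for $X$ to that for
$X\setminus X_s$. The functor $\check C$ is exact and commutes with filtered
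colimits. Since $X_s\subset V(p)$, the complex in \eqref{goal} is
$\check C(\Phi)$, where
\[
\Phi(V)=R\Gamma_{V(p)}(V,j_!\bF_p).
\]

Put $J=\cJ(V)$ and $B=C/J$. Fix compatible $p$-power roots of $p$ on $X^+$,
which define $p^\flat$. The ring $C$ has no $p$-torsion, and Frobenius is a
bijection $C/p^{1/p}\to C/p$, so $\hat C$ is perfectoid. So is $\hat B$,
because $J$ is generated by a compatible system of $p$-power roots
\cite[2.1.11]{CS}. As $B$ is reduced, its $p$-power torsion is killed by $p$.
Let $J^\flat$ be the kernel of the surjection $C^\flat\to B^\flat$, and put
$Q(V)=J^\flat[1/p^\flat]/J^\flat$. Note that $J^\flat\subset C^\flat$ has no
$p^\flat$-torsion. Applying \ref{inputs}(c) to $C$ and $B$, and then
Artin--Schreier theory to their tilts, gives functorially in $V$
\begin{equation}\label{AS}
\Phi\simeq\operatorname{fibre}\bigl(\mathrm{Frob}-1:Q[-1]\to Q[-1]\bigr).
\end{equation}

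Let $N$ be the kernel of the surjection $W(C^\flat)\to W(B^\flat)$. The
elements $p$ and $\theta=p-[p^\flat]$ are non-zero-divisors on both rings. Hence
$N/p=J^\flat$ and $N/\theta=\ker(\hat C\to\hat B)=\hat J$, so that
\[
J^\flat/p^\flat=N/(p,\theta)=J/p .
\]
Thus $Q$ has an exhaustive increasing filtration whose graded pieces are all
the presheaf $\cJ/p$. By \eqref{coh}, $\check C(\cJ/p)$ lies in degrees
$\ge d-1$. Hence so does $\check C(Q)$, and \eqref{AS} gives \eqref{goal}.
\end{proof}

\begin{cor}\label{keycoh}
In \ref{key}, the reduced cohomology of $H^+$ with coefficients in any
$\bF_\ell$ vanishes in degrees $\le n-2$. In particular $H^+$ is non-empty if
$n\ge1$, and connected if $n\ge2$.
\end{cor}

\begin{proof}
Since $Y^+$ is acyclic, we need $H^q(Y^+,j_!\bF_\ell)=0$ for $q<n$, where $j_!$
is extension by zero from $U^+$. In case (G) this is \ref{van} over the ground
field. In case (L), apply \ref{van} to $U\subset S=\Spec A$, with $d=n+1$. The
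sheaf $f_!\bar\eta_*\bF_\ell$ has zero stalk at $s$, so its $H^q$ on $Y$ is its
$H^{q+1}_s$ on $S$.
\end{proof}

\subsection{Lefschetz for \texorpdfstring{$\pi_1$}{pi1}}

A finite \'etale cover $E\to H$ extends uniquely to a finite \'etale cover
$\fE$ of the formal completion of $Y$ along $H$. We first show that $\fE$ has
enough functions.

\begin{lem}\label{alg}
In case \textup{(L)}, suppose that $A$ is complete and normal of dimension
$d\ge4$. Then $B=\Gamma(\fE,\cO)$ is finite over $A$. For each generic point
$\xi$ of $H$, the map $B\otimes_A\kappa(\xi)\to\cO(E_\xi)$ is surjective.
\end{lem}

\begin{proof}
Let $I$ define $\Spec A\setminus U$. As $U$ is affine, $A_\xi$ is a discrete
valuation ring, and we can write
\begin{equation}\label{one}
1=\sum_if_ig_i,\qquad f_i\in I,\quad g_i\in\cO(U).
\end{equation}
Let $\omega^\bullet$ be the dualising complex of $A$, shifted so that its first
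non-zero cohomology module $\omega$ is in degree $0$. Let
$\rho:\fE\to\Spec A$ be the natural flat map. For a finite $A$-module $N$ put
\[
N^*=R\Hom(N,\omega^\bullet),\qquad T^q(N)=H^q(\fE,\rho^*N^*).
\]
The $T^q$ form a contravariant $A$-linear $\delta$-functor. They are computed
from finitely many finite modules over $I$-adically complete rings, so each
$T^q(N)$ is derived $I$-complete.

\begin{claim}\label{tors}
If $N$ is supported on $V(I)$ and $q\le2$, then $T^q(N)$ is finite, and
$T^q(N)_\xi$ is the product of the stalks of $\rho^*H^q(N^*)$ at the points over
$\xi$. It vanishes for $q\neq1$.
\end{claim}

\begin{proof}[Sub-proof]
Suppose that $I^aN=0$. The cover $\fE$ defines a vector bundle $\cE$ on
$Y\cap\Spec A/I^a$. Extend $\cE^\vee\otimes N$ to a finite $A/I^a$-module $M$.
Then $T^q(N)=H^q(Y,M^*)$. By local duality, $R\Gamma_\fm(M^*)$ is concentrated
in degree $d$, so $T^q(N)=H^q(M^*)$ for $q\le d-2$. This module is finite, and
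its localisation at $\xi$ is $\Ext^q_{A_\xi}(M_\xi,\omega_\xi)$.
\end{proof}

\begin{claim}\label{free}
If $N$ is a fractional ideal, then $T^0(N)$ and $T^1(N)$ are finite, and
$T^1(N)_\xi=0$.
\end{claim}

\begin{proof}[Sub-proof]
Put $N'=N+\sum_ig_iN$, so that $N'/N$ is supported on $V(I)$. By \eqref{one},
the inclusion $N\to N'$ is the sum of the maps $g_i:N\to N'$ multiplied by the
$f_i$. So in the exact sequence
\[
T^q(N')\longrightarrow T^q(N)\longrightarrow T^{q+1}(N'/N)
\]
the first map has image in $I\,T^q(N)$. Thus $T^q(N)/I\,T^q(N)$ is a
subquotient of the last term. By \ref{tors} it is finite for $q\le1$, and it
vanishes at $\xi$ for $q=1$.

A derived $I$-complete module $T$ with $T=IT$ is zero \cite[Tag 09B9]{St}.
Applying this to the cokernel of a map from a finite free module shows that
$T^q(N)$ is finite for $q\le1$. The ordinary Nakayama lemma at $\xi$ then gives
$T^1(N)_\xi=0$.
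\end{proof}

Take $N=A$, and let $\varpi$ be a uniformiser at $\xi$. By \eqref{one},
$N'_\xi=\varpi^{-a}A_\xi$ with $a\ge1$. Since $T^1(N')_\xi=0$, the restriction
map
\[
\Gamma(\fE,\rho^*\omega)_\xi=T^0(A)_\xi\longrightarrow
T^1(N'/A)_\xi=\cE_\xi\otimes\omega_\xi/\varpi^a
\]
is surjective. Composing with a map $\omega\to A$ which is bijective at $\xi$
proves the second assertion. An injection $A\to\omega$ embeds $B$ in the finite
module $T^0(A)$, which proves the first.
\end{proof}

\begin{lem}\label{split}
In \ref{key}, suppose that $n\ge2$. Let $L$ be a line bundle on $Y$, and
$\bar\xi$ a geometric point of $H$. Suppose that the points of $E_{\bar\xi}$
are separated by finitely many sections $b\in\Gamma(\fE,L^e)$, with $e$
depending on $b$, each of which satisfies an equation
\begin{equation}\label{monic}
b^N+a_1b^{N-1}+\dots+a_N=0,\qquad a_i\in\Gamma(Y,L^{ei}).
\end{equation}
Then $E$ splits over $H\times_YY_1$, where $Y_1$ is the normalisation of $Y$ in
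some finite extension of its function field.
\end{lem}

\begin{proof}
Choose $Y_1$ so that all the roots of these equations are sections of the
corresponding $L^e$ on $Y_1$. Denote pull-back to $Y_1$ by a subscript $1$.
Completions of excellent normal rings are normal. So, over an affine open of
$Y_1$ on which $L$ is trivial, each connected component of $\fE_1$ is the formal
spectrum of a domain which is flat over $Y_1$. On such a component each $b$
equals exactly one of its distinct roots. This root is therefore constant on
each connected component of $E_1$.

It follows that a connected component of $E_1$ has at most one point over a
lift of $\bar\xi$. Since $H_1$ is connected, by \ref{keycoh}, every component
has degree one.
\end{proof}

\begin{proof}[Proof of \ref{key}]
By \ref{keycoh}, it remains to split a finite \'etale cover of $H^+$ when
$n\ge3$. After replacing $Y$ by a finite cover, we may suppose that $Y$ is
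normal and that the cover comes from some $E\to H$. It suffices to split $E$
after a finite surjective base change of $Y$, since $Y^+\to Y$ factors through
any such.

\emph{Case \textup{(L)}.} The completion $\hat A$ is normal. By \ref{alg} and
\ref{split}, with $L$ trivial, $E$ splits over a finite cover of
$\Spec\hat A$. The cover, its surjectivity and the splitting descend to an
$A$-algebra $C$ of finite type which maps to $\hat A$. By Popescu's
approximation theorem \cite{Po}, there is an $A$-algebra map $C\to A$. Base
change along it gives the required cover of $\Spec A$.

\emph{Case \textup{(G)}, with $H$ the support of an ample divisor.} Choose an
ample $L$ such that $R=\bigoplus_e\Gamma(Y,L^e)$ is generated by $R_1$, and
such that $H=V(h)$ as a set, for some $h\in R_1$. Then $A=\prod_eR_e$ is
complete and normal of dimension $n+1\ge4$. Pull $E$ back to the punctured
spectrum of $A/h$, and let $B$ be the ring of \ref{alg}. For $x\in R_1$ and
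$a\ge1$, expansion by degree is a map of $(R/h^a)_{(x)}$-algebras
\[
(A/h^a)[1/x]\longrightarrow(R/h^a)_{(x)}((x)).
\]
Tensor it with the algebra of $\fE$, pass to the limit in $a$, and glue in $x$.
This assigns to each $b\in B$ its homogeneous components
$b_e\in\Gamma(\fE,L^e)$, $e\in\bZ$.

Let $\bar\xi$ be a geometric generic point of $H$ at which $x\neq0$. It
determines a $\kappa(\bar\xi)((x))$-valued point over a generic point of
$\Spec A/h$. The value of $b$ on the sheet through $z\in E_{\bar\xi}$ is
$\sum_e(b_e/x^e)(z)\,x^e$. By \ref{alg}, $B$ separates the sheets, and so the
$b_e$ do. Each $b_e$ pulls back to an element of $B$, and is therefore integral
over $A$. The homogeneous part of degree $eN$ of a monic equation of degree $N$
has the form \eqref{monic}. So \ref{split} applies.

\emph{Case \textup{(G)} in general.} Since $U$ is affine, Goodman's theorem
\cite{Go} gives a birational map $Y'\to Y$, with $Y'$ normal and projective,
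such that the pre-image of $H$ supports an ample divisor. So $E$ splits over
the normalisation $Y'_1$ of $Y'$ in some finite extension. Let $Y_1$ be the
normalisation of $Y$ in the same extension. The map $Y'_1\to Y_1$ is proper
with geometrically connected fibres. Pull-back along it therefore preserves the
connected components of $E\times_YY_1$ and their degrees, and $E$ already
splits over $Y_1$.
\end{proof}

\section{Algebraic champs}

\subsection{Lefschetz for sheaves}

\begin{setup}\label{setup}
Let $\cY$ be a champ proper over a field, or the punctured spectrum of an
excellent Henselian local ring. Put $\delta(y)=\dim\overline{\{y\}}$. Let
$\cH\subset\cY$ be closed, with complement $\cU$ a union of $c\ge1$ opens with
affine moduli spaces.

Each link $L_y$ is again the punctured spectrum of an excellent Henselian local
ring. A geometric point $z$ of $L_y$ has the same link in $L_y$ as in $\cY$.
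Since excellent schemes are universally catenary,
\begin{equation}\label{dim}
\delta_{L_y}(z)=\delta(z)-\delta(y)-1 .
\end{equation}
\end{setup}

\begin{thm}\label{sheaves}
In \ref{setup}, let $g:\cX\to\cY$ be any map from a Noetherian champ, $F$ a
torsion sheaf on $\cX$, and $r\in\bZ$. Suppose that $F_x\to F(L_x)$ is
$(r+\delta(gx))$-truncated for every geometric point $x$ over $\cU$. Then
\[
F(\cX)\longrightarrow(g_*F)(\cH)
\]
is $(r+c-1)$-truncated.
\end{thm}

\begin{proof}
Put $m(x)=r+\delta(gx)$ over $\cU$, and $m(x)=\infty$ over $\cH$.

\emph{Step 1: $g$ is the identity and $c=1$.} By \ref{dev} we may take
$F=y_*K$, with $K$ torsion and $m(y)$-truncated. Choose a finite surjective
cover of $\cY$ by a scheme, lift $y$ to it, and let $Y$ be the closure of the
lift. Then $Y$ is an integral scheme of dimension $\delta(y)$. The pre-image of
$\cU$ in $Y$ is finite over the moduli space of $\cU$, so it is affine. Let
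$H\subset Y$ be the pre-image of $\cH$.

By \ref{plus}, $F$ is the direct image of the constant sheaf $K$ along the
integral map $Y^+\to\cY$. So $F(\cY)\to F(\cH)$ is the map $K\to K(H^+)$. If
$y\in\cH$ this is an equivalence. Otherwise $H^+$ is $(\delta(y)-2)$-connected
by \ref{key}, and the map is $r$-truncated by \ref{obs}.

\emph{Step 2: $g$ is the identity and $c>1$.} Let $\cU_1$ be one of the $c$
opens, with complement $\cH_1$. By Step 1, $F(\cY)\to F(\cH_1)$ is
$r$-truncated. Let $y\in\cH_1\cap\cU$, and let $L'_y\subset L_y$ be its link
in $\cH_1$. The map $\cU_1\to\cY$ is affine, so $L_y\setminus L'_y$ is affine.
Also $L_y$ lies over $\cU$. By \eqref{dim}, Step 1 applies on $L_y$ with $r$
replaced by $r+1+\delta(y)$. Hence both maps
\[
F_y\longrightarrow F(L_y)\longrightarrow F(L'_y)
\]
are $(r+1+\delta(y))$-truncated. So $F|_{\cH_1}$ satisfies the hypothesis of the
theorem with $r+1$ and $c-1$. By induction, $F(\cH_1)\to F(\cH)$ is
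$(r+c-1)$-truncated.

\emph{Step 3: any $g$.} By \ref{dev}, we need only treat $g_*x_*K=y_*K$, where
$y=gx$ and $K$ is torsion and $m(x)$-truncated. The map
$(y_*K)_z\to(y_*K)(L_z)$ is an equivalence unless $z$ and $y$ lie over the same
point of $\cY$. If they do, it is the map from an $m(x)$-truncated space to a
point. So Steps 1 and 2 apply to $y_*K$.
\end{proof}

\begin{rmk}
Take for $g$ the identity, and for $F$ the Eilenberg--MacLane sheaves of a
torsion abelian sheaf $G$. If $H^q_y(G)=0$ for $q<n-\delta(y)$ at all geometric
points of $\cU$, we obtain $H^q(\cY,\cH;G)=0$ for $q\le n-c$. There is no
restriction on the primes or on the ramification of $G$.

For general $g$, the space $(g_*F)(\cH)$ consists of sections over a tubular
neighbourhood of the hyperplane section. So \ref{sheaves} is an \'etale
counterpart of the theorems of Goresky and MacPherson \cite{GM} for non-proper
maps and maps with large fibres. For cohomology prime to the characteristic,
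compare \cite{AB}.
\end{rmk}

\subsection{Lefschetz for \texorpdfstring{$\Pi_n$}{Pi n}}

By \ref{groups}, the Main Theorem follows from

\begin{thm}\label{final}
Under either hypothesis of the Main Theorem, $\cH\to\cX$ is $(n-c)$-connected.
In particular $\et_q(\cX)\to\et_q(\cH)$ is an equivalence for $q<n-c$, and is
fully faithful for $q=n-c$.
\end{thm}

\begin{proof}
Let $F\in\et_{n-c}(\cX)$. In case (a), it suffices to show that the direct
images of $F$ and $F|_\cH$ on $S$ have the same stalks. By \ref{rev}(d) we may
therefore assume that $S$ is a geometric point. Both cases are now in the
situation of \ref{setup}.

On a strict localisation, $F$ is constant and $(n-c-1)$-truncated. By
\eqref{depth} and \ref{obs}, the map $F_x\to F(L_x)$ is
$(\delta(x)-c-1)$-truncated for $x\in\cU$. So \ref{sheaves} applies with
$r=-c-1$. It shows that $F(\cX)\to F(\cH)$ is $(-2)$-truncated, that is, an
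equivalence.
\end{proof}

Condition \eqref{depth} makes sense for any dimension function $\delta$, by
which we mean a function that falls by one under immediate specialisation in
every \'etale chart.

\begin{cor}\label{cut}
Let $\cX$ be an excellent champ with a dimension function, of homotopy depth at
least $n$. If $\cH\subset\cX$ is \'etale locally defined, as a set, by $c$
equations, then $\cH$ has homotopy depth at least $n-c$.
\end{cor}

\begin{proof}
Let $x\in\cH$, with links $L'_x\subset L_x$ in $\cH$ and $\cX$. By \eqref{dim},
$L_x$ has homotopy depth at least $n-\delta(x)-1$. By \ref{final}, the map
$L'_x\to L_x$ is $(n-c-\delta(x)-1)$-connected. Since $L_x$ is
$(n-\delta(x)-2)$-connected, $L'_x$ is $(n-c-\delta(x)-2)$-connected.
\end{proof}

The next variant has a Zariski local hypothesis at closed points. Its case
$n=4$ contains the theorem for $\Pi_2$ as it is stated in \cite{McQ}.

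\begin{cor}\label{zar}
Let $n\ge3$. Let $\cX$ be proper over a locally Noetherian quasi-separated
algebraic space $S$, and let $\cH$ be closed with complement $\cU$. Suppose
that for every $s\in S$:
\begin{enumerate}
\item[(a)] $\cU_s$ has affine moduli space, and satisfies \eqref{depth} at its
non-closed points;
\item[(b)] for each closed $x\in\cU_s$, with Zariski localisation $\cW$, the
map $\cW\setminus x\to\cW$ is bijective on $\pi_q$ for $q\le n-2$.
\end{enumerate}
Then $\pi_q(\cH)\to\pi_q(\cX)$ is bijective for $q\le n-2$.
\end{cor}

\begin{proof}
We must show that $K(\cX)\simeq K(\cH)$ for every $\pi$-finite
$(n-2)$-truncated space $K$. First let $S$ be the spectrum of a field. Let $V$
run over the complements of the finite sets of closed points of $\cU$, and put
$F=\varinjlim j_{V*}K$. The map $F_x\to F(L_x)$ is an equivalence at closed
points of $\cU$, and it is $K\to K(L_x)$ at the others. So \ref{sheaves}, with
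$r=-2$, gives $\varinjlim K(V)\simeq K(\cH)$. By Mayer--Vietoris,
\[
K(V)=K(V\setminus x)\times_{K(\cW\setminus x)}K(\cW).
\]
So by (b) all the transition maps are equivalences, and $K(\cX)\simeq K(\cH)$.

Since $n\ge3$, the conclusion passes to finite \'etale covers of $\cX$, and in
particular to finite separable extensions of the field. For general $S$,
consider the Nisnevich sheaves $S'\mapsto K(\cX_{S'})$ and
$S'\mapsto K(\cH_{S'})$. By \ref{rev}(d), their values on a Henselian local
ring are computed on its closed fibre. So they have the same stalks.
\end{proof}

\subsection{The remaining hypotheses}

\begin{scholion}[Pro-finite completion is necessary]\label{noncomplete}
Over $\bC$, let $C:q_3(x,y,z)=0$ be an irreducible nodal plane cubic. Let
$q_4=0$ be a quartic meeting it transversally in twelve points. The surface
\[
\Sigma=\{wq_3+q_4=0\}\subset\bP^3
\]
has a triple point $o$ at $x=y=z=0$. Its blow up $\tilde\Sigma$ at $o$ is the
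blow up of $\bP^2$ in the twelve points, and the exceptional curve over $o$ is
$C$. So $o$ is the only singularity, and $\Sigma$ is normal. Put
\[
P=\bP^3\times\bP^2,\qquad X=\Sigma\times\bP^2,\qquad
X'=\{u_0x+u_1y+u_2z=0\}\subset P,\qquad H=X\cap X' .
\]
Then $X'$ is smooth, and $H$ is a hyperplane section of the normal fourfold
$X$.

The incidence variety $\tilde H\subset\tilde\Sigma\times\bP^2$ is a
$\bP^1$-bundle over $\tilde\Sigma$. The map $\nu:\tilde H\to H$ is an
isomorphism away from $o\times\bP^2$, and it is finite because $C$ contains no
line. The pre-image $\tilde C$ of $o\times\bP^2$ is a $\bP^1$-bundle over $C$.
So there is an exact sequence of \'etale sheaves
\[
0\to\bQ_H\to\nu_*\bQ_{\tilde H}\oplus\bQ_{o\times\bP^2}\to
\nu_*\bQ_{\tilde C}\to0 .
\]
On a normal variety $\bQ$ is the derived direct image of $\bQ$ from the generic
point, so it has no higher \'etale cohomology. Therefore
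\[
H^2(H,\bQ)=H^1(\tilde C,\bQ)=\bQ,\qquad H^2(X,\bQ)=0 .
\]
The uncompleted \'etale homotopy types of $H$ and $X$ thus have different
$2$-types, although $X\setminus H$ is smooth and affine of dimension $4$. By
Mayer--Vietoris, the ample divisor $X\cup X'$ in the fivefold $P$ has
$H^3(X\cup X',\bQ)=\bQ$, whereas $H^3(P,\bQ)=0$. So the uncompleted theorem
also fails for a smooth ambient variety, and the torsion hypothesis in
\ref{sheaves} is needed.
\end{scholion}

\begin{scholion}[Excellence cannot be dropped]\label{nonexc}
As in \cite{Bh}, we use Heitmann's theorem \cite{He} that a complete local
$\bC$-algebra of depth at least $2$ is the completion of a Noetherian local
factorial domain. The ring
\[
T=\bC[[x_1,x_2,y_1,y_2,t]]/(x_iy_j)_{1\le i,j\le2}
\]
has depth $2$. Its spectrum consists of two threefolds meeting along a line.
After Henselising, we obtain a normal Henselian domain $A$ with completion $T$.
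It is catenary, since $T$ is equidimensional. Its punctured spectrum $Y$ is
therefore connected, and of homotopy depth at least $2$.

Choose $f\in A$ congruent to $t$ modulo $\fm^2$. The punctured spectrum of
$T/f$ is disconnected. By Fujiwara--Gabber rigidity, for which see \cite{HHW},
so is that of the Henselian ring $A/f$. Hence $Y\cap V(f)\to Y$ is not
bijective on $\pi_0$, and part (b) of the Main Theorem fails for $A$, with
$n=2$ and $c=1$.
\end{scholion}

\end{document}
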